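\documentclass[11pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\def\e{\varepsilon}
\def\O{\Omega}
\def\o{\omega}
\def\R{\mathbb{R}}
\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\1{\mathbf{1}}
\def\mc{\mathcal}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{hyp}[thm]{Hypothesis}
\newtheorem{ex}{Example}
\newtheorem{opb}{Open problem}

\begin{document}
\title{\bf Uniqueness and attractivity of random transition waves\\
for space-time heterogeneous KPP equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the reaction-diffusion equation
$$\partial_t u-\partial_{xx}u=f(t,x,u,\o),\quad x\in\R,\ t\in\R,$$
where $f$ is a KPP nonlinearity which is stationary ergodic in $(t,x)$. The
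model case is $f=\mu(t,x,\o)u(1-u)$, with $\mu$ measurable and lying between
two positive constants. No mixing or smallness is assumed. We classify the
random transition waves which are stationary in their moving frame: each speed
carries at most one wave, the minimal speed included, and the speeds that occur
are identified in terms of the linearized equation. We then show that the
slowest wave attracts the solutions with compactly supported or step-like
initial data. In every such medium the front converges to this wave almost
surely, in time average. Under a strict convexity condition, which holds in
particular for media that are static or independently renewed in time, the
convergence is uniform in space and holds in probability as $t\to+\infty$.
\end{abstract}

\section{Introduction}

The subject of this paper is the large time shape of the solutions of
\begin{equation}\label{eq}
\partial_t u-\partial_{xx}u=f(t,x,u,\o),\quad x\in\R,\ t\in\R,
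\end{equation}
where $f$ is of KPP type, with zeros $u=0$ and $u=1$. The parameter $\o$
belongs to a probability space $(\O,\mc F,\P)$, on which the translations of
the $(t,x)$-plane act through an ergodic group $(\pi_{t,x})$ of
measure-preserving maps.

When $f=f(u)$, the theory rests on three facts \cite{KPP,AW,Bramson}. Traveling
waves exist for the speeds $c\geq c^*=2\sqrt{f'(0)}$. Each speed carries only
one wave. The slowest wave attracts the solutions whose initial data decay fast.
All three facts persist in spatially periodic media \cite{BH02,HR,HNRR}.

Beyond periodicity, Berestycki and Hamel \cite{BH} and Shen \cite{Shen}
proposed general notions of waves. For ignition nonlinearities $f(x,u)$, such
waves exist, are unique and are attractive \cite{NoRy,MNRR}. The KPP case is
more delicate, because the front is driven by the medium far ahead of it. Waves
of bounded width may not exist \cite{NRRZ}, and in a random medium the solution
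issued from a step may have unbounded width \cite{CDS}. We therefore use
Shen's notion of random wave, which requires no uniformity in time. To remove
the freedom in the choice of the moving frame, we define the {\em position} of
a solution by
$$X_u(t):=\int_\R\big(u(t,x)-\1_{x<0}\big)\,dx,$$
whenever the integral converges absolutely. A solution defined for all $t\in\R$
is called {\em entire}.

\begin{defi}\label{def-wave}
A {\em random transition wave} is given by measurable functions
$\phi:\R\times\O\to(0,1)$ and $X:\R\times\O\to\R$ such that, for all $\o$ in an
invariant set of probability $1$, $X(0,\o)=0$ and
$$u(t,x):=\phi\big(x-X(t,\o),\Phi_t\o\big),\qquad\text{where }\
\Phi_t\o:=\pi_{t,X(t,\o)}\o,$$
is an entire solution of \eqref{eq} with position $X(t,\o)$. The wave has
{\em speed} $c\in\R$ if $X(t,\o)/t\to c$ a.s.\ as $t\to\pm\infty$. It is
{\em stationary} if $(\Phi_t)$ is a flow which preserves a probability measure
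equivalent to $\P$.
\end{defi}

Stationarity says that the medium and the profile, seen from the front, are in
statistical equilibrium. It is automatic when the medium depends on one variable
only. Indeed, if $\pi_{0,x}$ is the identity then $\Phi_t=\pi_{t,0}$, and if
$\pi_{t,0}$ is the identity then $\Phi_t$ is a time change of $\pi_{0,x}$, with
a velocity $X'=\int f\,dx$ bounded from below.

For KPP nonlinearities which depend on $t$ only, random transition waves were
constructed by Nadin and Rossi \cite{NR}. They left the critical case open, and
pointed out that one expects a wave of minimal speed to be attractive. Salako
and Shen \cite{SS} obtained a critical wave in that setting, and the stability
of the faster ones. When $f$ depends on $x$ only, Zlato\v s \cite{Zlatos} built
waves from solutions of the linearized equation, and Nadin \cite{Nadin}
introduced critical waves, defined by their steepness. Media that are general in
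$t$ and periodic in $x$ are treated in \cite{NR2}. Shen \cite{Shen17} gave
stability criteria for initial data having the same tail as a given wave.

When the medium is random in both variables, the speed of propagation is
understood through homogenization \cite{KV,NX}. We are not aware of any
published uniqueness or convergence theorem for the profile. In this case
neither the space translates nor the time translates of a solution are
solutions, so that sliding methods have nothing to start from. Our aims are the
following.

\begin{itemize}
\item Prove that a stationary random transition wave is determined by its speed,
and find all the speeds.
\item Prove that the slowest wave attracts the solutions of the Cauchy problem.
\end{itemize}

\section{Statement of the results}

\subsection{Hypotheses}

Solutions of \eqref{eq} take their values in $[0,1]$ and are understood in the
strong sense. The action $(t,x,\o)\mapsto\pi_{t,x}\o$ is jointly measurable, and
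ergodicity is only required for the whole group. We assume the following
throughout.

\begin{hyp}\label{hyp}
We have $f(t,x,u,\o)=u\,g(u,\pi_{t,x}\o)$, where $g$ is measurable, Lipschitz
continuous in $u\in[0,1]$, and satisfies, for some constants $0<m\le M$,
$$g(1,\o)=0,\qquad m\le-\partial_ug(u,\o)\le M.$$
We set $\mu(t,x,\o):=g(0,\pi_{t,x}\o)\in[m,M]$.
\end{hyp}

We often omit $\o$. The notation $o(R)$ stands for a quantity bounded in
absolute value by $\e R+C_\e$ for every $\e>0$, where $C_\e$ may depend on $\o$.

\subsection{The linearized equation}

Let $K(t,x;s,y)$ be the fundamental solution of
\begin{equation}\label{lin}
\partial_tZ-\partial_{xx}Z=\mu(t,x,\o)Z.
\end{equation}

\begin{prop}\label{pro:shape}
There is a deterministic convex function $L$, with
$v^2/4-M\le L(v)\le v^2/4-m$, such that a.s.
$$\log K(t,x;s,y)=-(t-s)L\Big(\frac{x-y}{t-s}\Big)+o(|s|+|t|+|x|+|y|)
\quad\text{for }t-s\ge1.$$
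\end{prop}

We set
$$H(p):=\sup_{v}\big(pv-L(v)\big),\qquad c^*:=\min_{p>0}\frac{H(p)}p,$$
and we call $p^*$ the smallest minimizer. By convex duality, $c^*$ is the
positive zero of $L$, $p^*$ is the left derivative of $L$ at $c^*$, and $H(p)/p$
decreases strictly from $+\infty$ to $c^*$ on $(0,p^*]$. We say that $p$ is
{\em extreme} if $H$ is affine on no neighborhood of $p$. The number $p^*$ is
extreme. Since $p^2+m\le H(p)\le p^2+M$, the extreme numbers are unbounded in
both directions.

\begin{defi}
An {\em exponential solution} with exponent $p$ is a measurable family
$Z_p(\cdot,\cdot,\o)$ of positive entire solutions of \eqref{lin} such that, on
an invariant set of probability $1$,
\begin{gather}
Z_p(t+s,x+y,\o)=Z_p(s,y,\o)\,Z_p(t,x,\pi_{s,y}\o),\label{cocycle}\\
\log Z_p(t,x,\o)=H(p)t-px+o(|t|+|x|).\nonumber
\end{gather}
We call $\mc P$ the set of exponents for which there is such a solution.
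\end{defi}

\begin{prop}\label{pro:exp}
Every extreme number belongs to $\mc P$. For $p\in\mc P$, the exponential
solution $Z_p$ is a.s.\ unique.
\end{prop}

These two propositions adapt known arguments to our setting. They are proved in
the Appendix.

\subsection{Classification of the stationary waves}

\begin{thm}\label{thm:class}
Assume Hypothesis \ref{hyp}.

1) Two stationary random transition waves with the same speed have a.s.\ the
same profile.

2) There is a stationary random transition wave with speed $c$ if and only if
$$c=H(p)/p\quad\text{for some }p\in\mc P\cap(0,p^*].$$
In particular, there is always exactly one such wave with the minimal speed
$c^*$.
\end{thm}

If $H$ is strictly convex, the speeds fill the half-line $[c^*,+\infty)$.
Example \ref{E:static} below shows that this fails in general. We call $\phi^*$
the profile of the wave with speed $c^*$. We will see that this wave is steeper
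than any entire solution, and that it is the limit of the solutions issued from a
step at time $s\to-\infty$.

\subsection{Convergence to the slowest wave}

Set
$$\bar p:=\inf\{q>p^*\ :\ q\text{ is extreme and }H(q)>c^*q\}<+\infty.$$
Let $u$ solve \eqref{eq} for $t>0$, with a measurable initial datum
$0\le u_0\le1$ which is not a.e.\ zero and satisfies
\begin{equation}\label{data}
u_0(x)\le Ce^{-qx}\quad\text{for some }C>0,\ q>\bar p.
\end{equation}
This includes steps and compactly supported data. For $\e\in[0,1)$ we set
$$x_\e(t):=\inf\{x\ge0: u(t,x)\le\e\},\qquad
D_\e(t):=\inf_{\xi\in\R}\ \sup_{0\le x\le x_\e(t)}
\big|u(t,x)-\phi^*(x-\xi,\pi_{t,\xi}\o)\big|.$$
Thus $D_\e$ compares $u$ with the wave over the whole region in which $u$ first
descends from $1$ to $\e$. As $x_0(t)=+\infty$, the quantity $D_0$ is the
uniform distance on the half-line.

\begin{thm}\label{thm:conv}
Assume Hypothesis \ref{hyp} and \eqref{data}.

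1) Almost surely, for every $\e\in(0,1)$,
$$\lim_{T\to+\infty}\frac1T\int_0^TD_\e(t)\,dt=0.$$

2) Assume in addition that
\begin{equation}\label{S}
H\text{ is not affine on any interval }[p^*,p^*+\delta],\ \delta>0.
\end{equation}
Then $\bar p=p^*$, and $D_0(t)\to0$ in probability as $t\to+\infty$.
\end{thm}

The half-line $x\le0$ is treated by reflection.

\begin{opb}
Does the uniform convergence in part 2) hold without \eqref{S}? Our argument
does not exclude that the front spends a positive fraction of the time in rare
regions of the medium, where islands form far ahead of it.
\end{opb}

Let us describe the method. The steepest entire solutions form an ordered
continuum, obtained as in \cite{KPP,Shen,Nadin}. It replaces the missing
translates. The KPP structure implies that the distance $\log\sup_x(V/U)$
between two solutions $U\le V$ does not increase in time. The central point is
that the continuum has finite mean length for this distance (Proposition
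\ref{pro:length}). Arc length then provides the invariant measure. A front which
moves with speed $c^*$ covers a length $o(t)$ of the continuum, whereas a front
with the wrong shape must cover it at a positive rate. This gives uniqueness and
part 1) of Theorem \ref{thm:conv}. Faster waves are not the steepest ones, and
their uniqueness comes from a separate argument on nodal domains.

\subsection{Examples}

\begin{ex}
{\em Media depending on $t$ only.} Here $H(p)=p^2+\E\mu$. The speeds fill
$[2\sqrt{\E\mu},+\infty)$ and \eqref{S} holds.
\end{ex}

\begin{ex}\label{E:static}
{\em Media depending on $x$ only.} Classically (see \cite{Freidlin}), $H$ is
constant on an interval $[-p_0,p_0]$, $p_0\ge0$, and strictly convex outside,
where its inverse is a Lyapunov exponent. Hence \eqref{S} holds. By
\eqref{cocycle}, $Z_p=e^{H(p)t}\varphi_p(x)$ with
$\varphi_p''+\mu\varphi_p=H(p)\varphi_p$. If some $p\in(-p_0,p_0)$ belonged to
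$\mc P$, then $\varphi_{-p_0},\varphi_p,\varphi_{p_0}$ would be three
independent solutions of the same second order equation. Thus, when $p_0>0$, the
set of speeds is the compact interval $[c^*,H(0)/p_0]$. The same upper bound was
found in \cite{LXZZ} for fronts of bounded width in almost periodic media.
\end{ex}

\begin{ex}
{\em Media renewed in time.} Let $(\mu_k)_{k\in\mathbb Z}$ be i.i.d.\ fields on
$[0,1)\times\R$, stationary in $x$, with $m\le\mu_k\le M$ and
$|\partial_{xx}\mu_k|\le C$. Let $\sigma$ be independent and uniform in $[0,1)$,
and set $\mu(t,x)=\mu_k(t-\sigma-k,x)$ for $k\le t-\sigma<k+1$. We use the shear
argument of \cite{BD}. The fields $\mu(t,x+vt)$ and $\mu(t,x+v\{t-\sigma\})$
have the same law, where $\{\cdot\}$ is the fractional part. By the Feynman--Kac
formula,
$$\frac{v^2}4-L(v)=\lim_{t\to+\infty}\frac1t\,\E\log\mathbf E
\exp\int_0^t\mu\big(s,b_s+v\{s-\sigma\}\big)ds,$$
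where $\mathbf E$ is the average over a Brownian bridge $b$. The right-hand side
becomes convex after adding $Cv^2/2$. So $L$ is convex and semiconcave, hence
differentiable, and $H$ is strictly convex. There is exactly one stationary wave
for each $c\ge c^*$, and the slowest one is uniformly attractive in probability.
\end{ex}

\section{Preliminary results}

\subsection{Comparison tools}

We extend $g$ by $0$ for $u\ge1$. Then $f$ is $M$-Lipschitz in $u$, and on
$[0,1]$ it satisfies $f\ge mu(1-u)$, $\partial_uf\le\mu$ and
$0\le\mu u-f\le Mu^2$. Away from the initial time, solutions are equicontinuous
and $\partial_xu$ is bounded, with deterministic bounds.

The functions $u$, $1-u$ and the differences of solutions solve equations
$\partial_tw-\partial_{xx}w=b(t,x)w$ with $|b|\le M$. The fundamental solution
of such an equation lies between $e^{\pm M(t-s)}$ times the heat kernel, and it
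represents all nonnegative solutions \cite{Aronson}. Since
$\frac{(x-z)^2}{1+\tau}\le(y-z)^2+\frac{(x-y)^2}\tau$, a positive solution
defined for times larger than $s-1$ satisfies the Harnack inequality
\begin{equation}\label{H}
\log w(t,x)\ge\log w(s,y)-\frac{(x-y)^2}{4(t-s)}-C(1+t-s),\qquad t>s.
\end{equation}

There are deterministic $\kappa,C>0$ such that solutions of \eqref{eq} defined
for times larger than $s-1$ satisfy
\begin{equation}\label{HT}
u(s,y)\big(1-u(t,x)\big)\le Ce^{-\kappa(t-s)}\quad\text{if }|x-y|\le\kappa(t-s).
\end{equation}
This follows by comparison with the nonlinearity $mu(1-u)$. By \eqref{H},
$u(s+1,\cdot)\ge C^{-1}u(s,y)$ on a large fixed interval around $y$. A cosine
subsolution brings $u$ to a fixed height in a time $C(1+|\log u(s,y)|)$. From
then on, $u$ converges to $1$ exponentially fast in a cone \cite{AW}.

We say that $u$ is {\em steeper} than $w$ at time $t$ if there are no $x_1<x_2$
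with $(u-w)(t,x_1)<0<(u-w)(t,x_2)$. We use Sturm's principle in the following
form, which expresses the total positivity of the fundamental solution
\cite{KM}. If two bounded solutions of \eqref{eq}, or of one of the above linear
equations, satisfy initially $u\ge w$ on the left of a point and $u\le w$ on its
right, then $u$ is steeper than $w$ at all later times.

Finally, we set
$$\mc R_t(u,w):=\sup_{x\in\R}\frac{u(t,x)}{w(t,x)}.$$
If $w$ is a solution and $\lambda\ge1$, then $\lambda w$ is a supersolution.
Therefore
\begin{equation}\label{ratio}
t\mapsto\max\big(1,\mc R_t(u,w)\big)\ \text{ is nonincreasing.}
\end{equation}
The next lemma says that this quantity can only stall because of the leading
edge.

\begin{lem}\label{lem:contact}
For all $\e\in(0,1)$ there is $\delta>0$ with the following property. Let $u,w$
be positive solutions on $[t-1,t]\times\R$ such that $\mc R_t(u,w)\ge1+\e$.
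Assume that $\mc R_{t-1}(u,w)<\mc R_t(u,w)+\delta$, or that
$\mc R_t(u,w)=+\infty$. Then there is $\bar x$ such that
$w(t,\bar x)<\min(\e,u(t,\bar x))$. If $u$ is steeper than $w$ at time $t$, it
follows that $u(t,\cdot)\ge w(t,\cdot)$ on $(-\infty,\bar x]$.
\end{lem}

\begin{proof}
The case $\mc R_t=+\infty$ is clear. Otherwise let
$\lambda:=\mc R_{t-1}\ge1+\e$. The function $\zeta:=\lambda w-u\ge0$ satisfies
$$\partial_t\zeta-\partial_{xx}\zeta+M\zeta\ge\lambda f(w)-f(\lambda w)
\ge mw\min(\e w,1-w).$$
By the equicontinuity of $w$, there is $\delta\in(0,\e/2)$, depending only on
$\e$, such that $\zeta(t,x)\ge\delta$ whenever $\e\le w(t,x)\le1-\e/4$. Where
$w>1-\e/4$ we have $u/w\le1+\e/2$. Hence $u/w\le\lambda-\delta<\mc R_t$ at all
the points where $w(t,\cdot)\ge\e$. It suffices to take a point $\bar x$ at which
$u/w$ is close to $\mc R_t$.
\end{proof}

\subsection{Spreading estimates}

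By Proposition \ref{pro:shape} and the Gaussian bounds, a.s., for all $r\in\R$,
\begin{equation}\label{L}
\int_\R K(t,x;s,y)e^{-ry}dy=\exp\big(H(r)(t-s)-rx+o(|s|+|t|+|x|)\big),\qquad t>s.
\end{equation}
The same holds with an extra factor $e^{o(|y|)}$ in the integral; for the upper
bound, replace $r$ by $r\pm\delta$. This will provide all our upper bounds. The
lower bounds come from the next lemma, in which $\o$ satisfies Proposition
\ref{pro:shape}.

\begin{lem}\label{lem:spread}
Let $r_n\to+\infty$ and $(s_n,y_n,t_n,x_n)/r_n\to(s,y,t,x)$, with $s<t$. Let
$u_n$ solve \eqref{eq} for times larger than $s_n-1$. Assume that, for some
$\alpha\ge0$,
$$u_n(s_n,y_n)\ge e^{-\alpha r_n+o(r_n)},\qquad
\alpha+(t-s)L\Big(\frac{x-y}{t-s}\Big)<0.$$
Then $u_n(t_n,x_n)\to1$. This applies in particular if $\alpha=0$ and
$0\le x-y<c^*(t-s)$.
\end{lem}

\begin{proof}
Take $t'<t$ for which the second inequality still holds. Set
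$v:=(x-y)/(t'-s)$ and
$\beta(\tau):=\liminf r_n^{-1}\log u_n(s_n+\tau r_n,y_n+v\tau r_n)$. We claim
that, for $\delta>0$,
$$\beta(\tau+\delta)\ge\min(\beta(\tau),-2M\delta)-\delta L(v).$$
By \eqref{H}, at time $s_n+\tau r_n+1$ we have $u_n\ge\eta_n\1_I$, where $I$ is
the unit interval centered at $y_n+v\tau r_n$, $\eta_n\le e^{-2M\delta r_n}$ and
$\liminf r_n^{-1}\log\eta_n=\min(\beta(\tau),-2M\delta)$. The solution $w$ with
this initial datum stays below $e^{-M\delta r_n}$ during a time $\delta r_n$.
Thus $f(w)\ge(\mu-Me^{-M\delta r_n})w$, and $w\ge\frac12\eta_n\int_IK$ during
that time, for $n$ large. Proposition \ref{pro:shape} gives the claim.

As $L(v)<0$, induction yields
$\beta(k\delta)\ge\min(-\alpha-k\delta L(v),-2M\delta)$. Taking
$\delta=(t'-s)/k$ and $k\to\infty$, we get $\beta(t'-s)=0$. We conclude with
\eqref{HT}.
\end{proof}

We will also use the following consequence of the multiparameter ergodic theorem.
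If $\P(G)>0$ then, a.s.,
\begin{equation}\label{dense}
\text{for all $z\in\R^2$ there are points $z_r=rz+o(r)$, $r\to+\infty$, such that }
\pi_{z_r}\o\in G.
\end{equation}

\subsection{From ordered families to stationary waves}

An entire solution $U$ is called a {\em $c$-front} if, whenever $r_n\to+\infty$
and $(t_n,x_n)/r_n\to(t,x)$, we have $U(t_n,x_n)\to1$ if $x<ct$ and
$U(t_n,x_n)\to0$ if $x>ct$. Using this property at $(t\mp\delta,x)$ together
with \eqref{HT}, we see that the convergence is exponential in $r_n$. Hence a
$c$-front has a position, and $X_U(t)=ct+o(|t|)$.

Given a random transition wave, we call $\chi_t(x):=x+X(t,\pi_{0,x}\o)$ the
position at time $t$ of the solution which is located at $x$ at time $0$.

\begin{lem}\label{lem:transport}
Let $\rho\ge0$ be integrable on $\O$. The measure $\rho\,\P$ is invariant under
$\Phi_t$ if and only if, a.s., $\chi_t$ sends $\rho(\pi_{0,x}\o)dx$ to
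$\rho(\pi_{t,x}\o)dx$.
\end{lem}

\begin{proof}
For $F\ge0$ on $\O\times\R$, set $\bar F(\o):=\int F(\pi_{-t,-y}\o,y)dy$. Every
nonnegative function on $\O$ is of this form. By the invariance of $\P$,
$$\E\!\int F(\o,\chi_t(x))\rho(\pi_{0,x}\o)dx=\E[\rho\,\bar F\circ\Phi_t],\qquad
\E\!\int F(\o,y)\rho(\pi_{t,y}\o)dy=\E[\rho\bar F].\qedhere$$
\end{proof}

A {\em foliation} is a set of entire solutions, given for each $\o$ in an
invariant set of probability $1$, with the following properties.
\begin{itemize}
\item For all $(t,x)$ and $\theta\in(0,1)$, exactly one member takes the value
$\theta$ at $(t,x)$. For $(t,x)=(0,0)$ we call it $U_\theta$. It is measurable in
$\o$.
\item The members for $\pi_{s,y}\o$ are the translates $U(s+\cdot,y+\cdot)$ of
the members for $\o$.
\end{itemize}
The members are then strictly ordered and depend continuously on $\theta$.
Suppose that they are all $c$-fronts. By monotone convergence, for each $x\in\R$
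exactly one member $U^x$ has position $x$ at time $0$. Therefore
$\phi(\cdot,\o):=U^0(0,\cdot)$ is the profile of a random transition wave with
speed $c$, and $(\Phi_t)$ is a flow. The functions
$\phi(\cdot-\xi,\pi_{t,\xi}\o)$, $\xi\in\R$, are the members at time $t$.

For two members $U\le V$, we define the {\em length}
$$\ell_t(U,V):=\sup\sum_{i=1}^k\log\mc R_t(V_i,V_{i-1}),$$
where the supremum is over all chains of members $U=V_0\le\dots\le V_k=V$.
Refining a chain increases the sum, so $\ell_t$ is additive. By \eqref{ratio} it
is nonincreasing in $t$. Since $\mc R_t$ is lower semicontinuous, the
intermediate members can be taken in any dense subfamily. We set
$\Lambda(x):=\ell_0(U^0,U^x)$ for $x\ge0$ and $\Lambda(x):=-\ell_0(U^x,U^0)$ for
$x<0$. This is an increasing function with stationary increments.

\begin{lem}\label{lem:fol}
If $\E\Lambda(1)<+\infty$, then $\Lambda(x)=O(|x|)$ a.s.\ as $|x|\to\infty$, and
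the wave is stationary.
\end{lem}

\begin{proof}
By Birkhoff's theorem, $\Lambda(x)/x$ tends to a limit $\bar\Lambda(\o)$ with
mean $\E\Lambda(1)$. Let $t>0$. We have
$$\ell_t(U^x,U^{x'})=\Lambda(\chi_t(x'),\pi_{t,0}\o)-\Lambda(\chi_t(x),\pi_{t,0}\o).$$
The law of $\chi_t(n)-n$ does not depend on $n$, so
$\ell_t(U^0,U^n)/n\to\bar\Lambda(\pi_{t,0}\o)$ in probability. Birkhoff's
theorem then gives $\E\ell_t(U^0,U^1)=\E\ell_0(U^0,U^1)$. As $\ell_t\le\ell_0$,
we deduce that $\ell_t=\ell_0$ a.s. In other words, $\chi_t$ sends the measure
$d\Lambda(\cdot,\o)$ to $d\Lambda(\cdot,\pi_{t,0}\o)$.

For $x<x'$, the number $\chi_t(x')-\chi_t(x)=\int(U^{x'}-U^x)(t,z)dz$ lies
between $e^{\pm Mt}(x'-x)$. So $\chi_t$ also matches the absolutely continuous
parts of these measures. Their densities are $\rho(\pi_{0,x}\o)$ and
$\rho(\pi_{t,x}\o)$, where $\rho:=\limsup_kk\Lambda(1/k)$ is integrable. By Lemma
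\ref{lem:transport}, $\rho\,\P$ is invariant.

It remains to show that $\rho>0$ a.s. For each $z$ we have
$0\le(U^{x'}-U^x)(0,z)\le\Lambda(x')-\Lambda(x)$. Thus the measures
$d_xU^x(0,z)$ are dominated by $d\Lambda$. Their integral in $z$ is the Lebesgue
measure, which is therefore absolutely continuous with respect to $d\Lambda$.
This implies that $\Lambda'>0$ a.e.
\end{proof}

\section{The critical solutions}

\subsection{Construction}

We call $u^{s,y}$ the {\em step solution}, with $u^{s,y}(s,x)=\1_{x<y}$. It is
steeper than any solution defined for $t\ge s$. Following \cite{Nadin}, we say
that an entire solution $0<U<1$ is {\em critical} if it is steeper than every
entire solution, at all times.

\begin{lem}\label{lem:crit}
The critical solutions form a foliation. If $s_n\to-\infty$ and
$u^{s_n,y_n}(0,0)\to\theta\in(0,1)$, then $u^{s_n,y_n}\to U_\theta$ locally
uniformly. Moreover, let $u$ be critical and $w$ be entire, or let $u$ be a step
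solution and $w$ be critical. Then
\begin{equation}\label{steep}
u(t,x_0)=w(t,x_0)\quad\Longrightarrow\quad
(x-x_0)(u-w)(t,x)\le0\ \text{ for all }x.
\end{equation}
\end{lem}

\begin{proof}
Two critical solutions are each steeper than the other, so they are ordered at
every time. By the comparison principle and the strong maximum principle, they
are either equal or strictly ordered in $\R^2$. For $s<t$, the function
$y\mapsto u^{s,y}(t,x)$ increases continuously from $0$ to $1$. Choose $y$ so
that it equals $\theta$, and let $s\to-\infty$. Every limit is critical and takes
the value $\theta$ at $(t,x)$. This proves existence, convergence and
measurability. For \eqref{steep}, replace the critical solution by slightly lower
and slightly higher ones, use steepness, and pass to the limit.
\end{proof}

Until Section \ref{sec:fast}, the symbols $U_\theta$, $U^x$, $\ell_t$ and
$\Lambda$ refer to this foliation.

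\subsection{Critical solutions are fronts}

At this stage we do not know whether the critical solutions have limits as
$x\to\pm\infty$. We first find one which decays.

\begin{lem}\label{lem:one}
Let $0<p<p^*$. With probability at least $1/2$, some critical solution satisfies
$U(0,x)\le e^{-px}$ for all large $x$.
\end{lem}

\begin{proof}
By \eqref{steep}, it suffices to find an entire solution $0<V<1$ with this
property.

{\em Step 1: a level function.} Let $z^a$ be the solution with
$z^a(0,x)=\min(1,e^{a-p^*x})$. For $t\ge1$, let $A(t,x)$ be the unique $a$ such
that $z^a(t,x)=1/2$. The function $A$ is continuous, and \eqref{L} gives
\begin{equation}\label{A1}
A(t,x)\ge p^*(x-c^*t)+o(t+|x|).
\end{equation}
By \eqref{ratio}, $z^{a-b}\ge e^{-b}z^a$ for $b\ge0$. Thus \eqref{HT} provides a
deterministic $\tau_0$ such that
\begin{equation}\label{A2}
A(t+\tau,x)\le A(t,x)-\kappa\tau/2\quad\text{for }t\ge1,\ \tau\ge\tau_0.
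\end{equation}

{\em Step 2: good times.} Let $\e>0$ be small and set $v:=c^*-\e$,
$\gamma:=1-4p^*\e/\kappa$ and
$$h(n):=\min\{A(s,y)\ :\ s\ge1,\ vs\le y\le vn\},\qquad j(n):=h(n)+2p^*\e n.$$
The sequence $h$ is nonincreasing, and $j(n)\ge p^*\e n+o(n)$ by \eqref{A1}. Call
$n$ {\em good} if $j(k)\ge j(n)$ for all $k\ge n$. The sequence
$\min_{k\ge n}j(k)$ can increase between $n$ and $n+1$ only if $n$ is good, and
then by at most $2p^*\e$. So the good integers have lower density at least $1/2$
(this is Pliss' argument). By Fatou's lemma,
$\limsup\P(n\text{ is good})\ge1/2$. Consequently, with probability at least
$1/2$, there are infinitely many $n$ which are good for $\pi_{-n,-vn}\o$.

{\em Step 3: the limit.} For these $n$, take the solution $z^{h(n)}$ associated
with $\pi_{-n,-vn}\o$, and translate it so that $(n,vn)$ becomes the origin. We
obtain a solution $V_n$ in the medium $\o$, defined for $t>-n$. By the definition
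of $h$,
$$V_n(s_n,y_n)=1/2\quad\text{for some }s_n\ge1-n,\quad vs_n\le y_n\le0.$$
Hence $\liminf V_n(1,0)>0$: use \eqref{H} along subsequences where $s_n$ is
bounded, and Lemma \ref{lem:spread} along those where $s_n\to-\infty$. On the
other hand, for integers $k\ge\tau_0/(1-\gamma)$, \eqref{A2} and the goodness of
$n$ yield
$$A(n+\gamma k,v(n+k))\ge h(n+k)+2p^*\e k\ge h(n).$$
This means that $V_n(\gamma k,vk)\le1/2$. A subsequence of $(V_n)$ therefore
converges to an entire solution $0<V<1$ such that $V(\gamma k,vk)\le1/2$ for
large $k$.

{\em Step 4: decay.} Since $p<p^*$, there is $b\in(0,c^*)$ such that
$pb+L(c^*-b)<0$. We take $\e$ so small that $pb+\gamma L((v-b)/\gamma)<0$.
Suppose that $V(0,x_i)>e^{-px_i}$ with $x_i\to+\infty$, and let
$k_i:=\lfloor x_i/b\rfloor$. Lemma \ref{lem:spread}, with $r_i=k_i$ and
$\alpha=pb$, gives $V(\gamma k_i,vk_i)\to1$. This is a contradiction.
\end{proof}

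\begin{prop}\label{pro:front}
Almost surely, every critical solution $U$ is a $c^*$-front and, for all
$0<p<p^*$ and $c>c^*$, there is $C$ such that
\begin{equation}\label{tail}
U(t,x)\le Ce^{-p(x-ct)}\quad\text{for }t\ge0,\ x\in\R.
\end{equation}
\end{prop}

\begin{proof}
Let $p,c$ be rational. We apply Lemma \ref{lem:one} with an exponent
$p'\in(p,p^*)$ such that $H(p')<cp'$, and then \eqref{L}. We find deterministic
$\theta$ and $C$ such that the event $G$ on which $U_\theta$ satisfies
\eqref{tail} has positive probability. Let $r_n\to+\infty$, $s<0$ and $y\le0$. By
\eqref{dense}, there are points $(s_n,y_n)=r_n(s,y)+o(r_n)$ and critical
solutions $W_n$ such that
\begin{equation}\label{Wn}
W_n(s_n,y_n)=\theta,\qquad W_n(t,x)\le Ce^{-p(x-y_n-c(t-s_n))}\ \text{ for }t\ge s_n.
\end{equation}
Let $U$ be critical. If $y>c^*s$, then $W_n(0,0)\to1$ by Lemma \ref{lem:spread},
so $U\le W_n$ for large $n$. This proves \eqref{tail}. If $y<cs$, then
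$W_n(0,0)\to0$, so $U\ge W_n$ for large $n$.

Now let $(t_n,x_n)/r_n\to(t,x)$. Take $s$ very negative,
$y:=c^*s+(x-c^*t)/2$, and $c$ close to $c^*$. If $x>c^*t$, then $U\le W_n$, and
\eqref{Wn} gives $U(t_n,x_n)\to0$. If $x<c^*t$, then $U(s_n,y_n)\ge\theta$, and
Lemma \ref{lem:spread} gives $U(t_n,x_n)\to1$.
\end{proof}

The critical solutions thus define a random transition wave with speed $c^*$. We
call $\phi^*$ its profile. Its stationarity will be proved in Section
\ref{sec:length}.

\section{Proof of the convergence results}

We fix $q>\bar p$, an extreme number $q_0\in(p^*,q)$ with $H(q_0)>c^*q_0$, and
$c'\in(c^*,H(q_0)/q_0)$. We write $u^y:=u^{0,y}$. A solution $u$ is called
{\em admissible} if $u_0=1$ on $(-\infty,0)$ and $u_0\le Ce^{-qx}$. By \eqref{L}
with $r=p^*$, an admissible solution satisfies
\begin{equation}\label{far}
u(t,x)\le\exp\big(p^*(c^*t-x)+o(t+|x|)\big),\qquad t\ge0.
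\end{equation}
The almost sure statements below hold for all admissible solutions at once.

It is enough to prove Theorem \ref{thm:conv} for admissible solutions, possibly
with random initial data. Indeed, let $u$ be as in the theorem and let $\eta>0$.
By \eqref{HT}, there is a deterministic $t_0$ such that $(1+\eta)u(t,0)\ge1$ for
$t\ge t_0$. Let $\tilde u$ be the solution which at time $t_0$ equals $1$ for
$x<0$ and $u(t_0,x)$ for $x\ge0$. After a shift in time it is admissible.
Comparison on the half-line gives $u\le\tilde u\le(1+\eta)u$ for $x\ge0$,
$t\ge t_0$.

\subsection{Comparison with step solutions}

The ratio of two step solutions is unbounded, but we can bound it in a cone
containing the front. Sturm's principle lets us carry out the comparison far
ahead of the front, where the equation is almost linear. It is used in a similar
spirit in \cite{CDO}.

\begin{lem}\label{lem:N}
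Almost surely, there are a continuous function $Y_0(x)=e^{q_0x+o(|x|)}$ and a
nondecreasing function $\sigma:\R\to(0,+\infty)$ such that, for every solution $u$
with initial datum $u_0$ and every $y\in\R$,
\begin{equation}\label{N}
u(t,x)\le\Big(1+\frac1{\sigma(y)}\int_y^{+\infty}u_0Y_0\Big)u^y(t,x)
\quad\text{for }t\ge1,\ x\le c't.
\end{equation}
\end{lem}

\begin{proof}
The medium $\mu(-t,-x)$ has the same function $L$. Applying Proposition
\ref{pro:exp} to it, we get a positive solution $Y$ of
$-\partial_tY-\partial_{xx}Y=\mu Y$ with $\log Y=q_0x-H(q_0)t+o(|t|+|x|)$. Set
$$Y_0:=Y(0,\cdot),\qquad\sigma(y):=\inf_{t\ge1}\int_{c't}^{+\infty}u^y(t,x)Y(t,x)\,dx.$$

We show that $\sigma(y)>0$. Take $\gamma\in(0,1]$ with
$r:=q_0/(1+\gamma)\ge p^*$. By convexity, $H(r)/r<H(q_0)/q_0$, that is,
$(1+\gamma)H(r)<H(q_0)$. Let $z$ solve \eqref{lin} with initial datum
$\1_{x<y}$. By \eqref{L} with the exponents $r\pm\delta$, the function
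$z^{1+\gamma}Y$ is integrable on $(0,+\infty)\times\R$. For $\lambda\in(0,1)$,
the solution $w$ of \eqref{eq} with initial datum $\lambda\1_{x<y}$ lies below
$u^y$ and $\lambda z$. As $\mu w-f(w)\le Mw^{1+\gamma}$, Duhamel's formula gives
$$\int_\R u^yY(t,x)\,dx\ge\lambda\int_{-\infty}^yY_0
-M\lambda^{1+\gamma}\int_0^{+\infty}\!\!\int_\R z^{1+\gamma}Y.$$
For small $\lambda$ the right-hand side is a positive constant. Moreover
$\int_{-\infty}^{c't}Y(t,x)dx\to0$ as $t\to+\infty$, because $q_0c'<H(q_0)$. Thus
$\sigma(y)>0$.

Now let $\zeta$ solve $\partial_t\zeta-\partial_{xx}\zeta=g(u^y)\zeta$ with
initial datum $u_0\1_{x>y}$. The function $u^y+\zeta$ is a supersolution of
\eqref{eq}, so $u\le u^y+\zeta$. Sturm's principle, applied to $\lambda u^y$ and
$\zeta$ for all $\lambda>0$, shows that $\zeta/u^y$ is nondecreasing in $x$. Since
$g(u^y)\le\mu$, for $t\ge1$ and $x\le c't$ we obtain
$$\frac{\zeta(t,x)}{u^y(t,x)}\,\sigma(y)\le\int_\R\zeta Y(t,\cdot)
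\le\int_y^{+\infty}u_0Y_0.\qedhere$$
\end{proof}

\begin{lem}\label{lem:phase}
Almost surely, for every admissible $u$ and every $\e\in(0,1/2)$, there is
$y\in\R$ such that, for all large $t$,
$$u^y(t,\cdot)\le(1+\e)u(t,\cdot)\ \text{ in }\R,\qquad
u(t,\cdot)\le(1+\e)u^y(t,\cdot)\ \text{ in }(-\infty,x_\e(t)].$$
\end{lem}

\begin{proof}
By \eqref{ratio}, $\mc R_t(u^y,u)$ decreases to a limit $F(y)\in[1,+\infty]$. The
function $F$ is nondecreasing and $F(0)=1$. Let $y^*:=\sup\{y:F(y)=1\}$. The first
inequality holds for every $y<y^*$. By \eqref{far}, $x_\e(t)\le c't$ for large
$t$. If $y^*=+\infty$, the second inequality follows from \eqref{N} with $y$
large.

If $y^*<+\infty$, we use \eqref{N} to choose $y<y^*<y'$ such that
$u^{y'}\le(1+\e)u^y$ for $t\ge1$, $x\le c't$. We apply Lemma \ref{lem:contact}
to $u^{y'}$ and $u$, with a parameter smaller than $\e$ and $F(y')-1$. For all
large $t$, it gives a point $\bar x$ with $u(t,\bar x)<\e$, on the left of which
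$u\le u^{y'}$. Since $u\ge u^0\ge1/2$ for $x\le0$, we have $\bar x\ge x_\e(t)$.
\end{proof}

\subsection{The medium seen by the front}

Lemma \ref{lem:crit} gives convergence when the initial time tends to $-\infty$
and the point of observation is fixed. To follow a given solution forward in
time, we need to know that its front visits typical points of the medium.

Fix $p\in(0,p^*)$ and $\e_0\in(0,1)$. By Lemma \ref{lem:crit}, Proposition
\ref{pro:front} and Egorov's theorem, there is an event $G$ with
$\P(G)\ge1-\e_0$ such that, for all $\vartheta\in(0,1/2)$ and $R>0$, the
following hold uniformly in $\o\in G$:
\begin{gather}
U_{1-\vartheta}(0,x)\le C_\vartheta e^{-px}\ \text{ in }\R,\qquad
U_\vartheta(0,x)\ge c_{\vartheta,R}>0\ \text{ for }x\le R,\label{G1}\\
\lim_{s\to-\infty}\ \sup\big\{\|u^{s,y}(0,\cdot)-U_{\theta}(0,\cdot)\|_\infty\ :\
\theta=u^{s,y}(0,0)\in[\vartheta,1-\vartheta]\big\}=0.\label{G2}
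\end{gather}
The convergence in \eqref{G2} is uniform in $x\in\R$ because \eqref{steep}
controls the tails.

Let $w^a$ be the solution with initial datum $\min(1,e^{-q(x-a)})$. By
\eqref{ratio},
\begin{equation}\label{wa}
w^a\le w^{a'}\le e^{q(a'-a)}w^a\quad\text{for }a\le a'.
\end{equation}
Fix $\theta\in(0,1)$. For $t\ge1$, let $a_t(x)=a_t^\theta(x)$ be the unique $a$
such that $w^a(t,x)=\theta$, and set
$$I_t(n):=\{x\in\R\ :\ \pi_{t,x}\o\in G,\ 0\le a_t(x)<n\}.$$
Since $a_t(x,\o)=x+a_t(0,\pi_{0,x}\o)$, every event $E$ satisfies
\begin{equation}\label{mass}
\E\,\big|\{x:\pi_{0,x}\o\in E,\ 0\le a_t(x)<n\}\big|=n\,\P(E).
\end{equation}
In particular $\E|I_t(n)|=n\P(G)$. We write
$$\Delta(t,u):=\inf_{U\text{ critical}}\|u(t,\cdot)-U(t,\cdot)\|_\infty.$$

\begin{lem}\label{lem:I}
1) There is an a.s.\ finite random variable $B$ such that, for all $n$,
$|I_t(n)|\le qn/p+B$ when $t$ is large enough.

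2) The random variables $|I_t(n)|/n$, $t\ge1$, $n\ge1$, are uniformly integrable.

3) Almost surely, for every admissible $u$ and every $n$, $\Delta(t,u)\to0$ as
$t\to+\infty$ along the times at which $I_t(n)\ne\emptyset$.
\end{lem}

\begin{proof}
1) Let $x\in I_t(n)$. Then $u^0(t,x)\le w^0(t,x)\le\theta$, and
$w^0(t,x)\ge\theta e^{-qn}$ by \eqref{wa}. By \eqref{N} and \eqref{far}, there are
a random $B_1$ and a deterministic $\delta>0$ such that, for $t\ge1$,
$$w^0\le B_1u^0\ \text{ if }x\le c't,\qquad w^0\le B_1e^{-\delta x}\ \text{ if }x\ge c't.$$
If $x<x'\le c't$ both belong to $I_t(n)$, then \eqref{steep} and \eqref{G1} give
$$\theta e^{-qn}/B_1\le u^0(t,x')\le Ce^{-p(x'-x)}.$$
So $I_t(n)\cap(-\infty,c't]$ has diameter at most $qn/p+B$, for a suitable $B$.
The other points of $I_t(n)$ lie in $[c't,(qn+\log(B_1/\theta))/\delta]$, which is
empty for large $t$. This proves 1). After increasing $B$, it also gives a
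deterministic $C$ such that
\begin{equation}\label{Ibound}
|I_t(n)|\le Cn+B\quad\text{for all }t\ge1,\ n\ge1.
\end{equation}

2) We have $|I_t(n)|=J_0+\dots+J_{n-1}$, where
$J_k(\o):=|I_t(1)|(\pi_{0,k}\o)$. It is thus enough to consider $J_0$. Fix $B_0$
and call an integer $k$ {\em regular} if $B(\pi_{0,k}\o)\le B_0$. The event $E_0$
that no $k\le0$ is regular is invariant under $\pi_{0,1}$, up to a null set. By
\eqref{Ibound} and Birkhoff's theorem,
$$\E[J_0;E_0]\le C\,\P(E_0)\le C\,\P(B>B_0).$$
Let $N$ be the first positive regular integer. Decomposing according to the last
regular $k\le0$, we find
$$\E[J_0\1_{J_0>A};E_0^c]=\E\Big[\1_{B\le B_0}\sum_{0\le k<N}J_k\1_{J_k>A}\Big]
\le\E\big[\1_{B\le B_0}(CN+B_0)\1_{CN+B_0>A}\big].$$
The last term does not depend on $t$. It tends to $0$ as $A\to+\infty$, since
$\E[N\1_{B\le B_0}]\le1$ by Kac's lemma. As $B_0$ is arbitrary, 2) follows.

3) Let $t_j\to+\infty$ and $x_j\in I_{t_j}(n)$. By the proof of 1),
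$u^0(t_j,x_j)$ stays in a compact subset of $(0,1)$. By \eqref{far},
$x_j\le c^*t_j+o(t_j)$. Let $\eta\in(0,1/2)$. By \eqref{N}, \eqref{steep},
\eqref{G1} and \eqref{far}, there is $R>0$ such that $u(t_j,\cdot)\le\eta$ on
$[x_j+R,+\infty)$ for large $j$. By \eqref{G1} and \eqref{G2}, there is
$\e\in(0,\eta)$ such that $u(t_j,\cdot)\ge u^0(t_j,\cdot)>\e$ on
$(-\infty,x_j+R]$ for large $j$. Hence $x_\e(t_j)\ge x_j+R$, and Lemma
\ref{lem:phase} provides $y$ such that, for large $j$,
$$\|u(t_j,\cdot)-u^y(t_j,\cdot)\|_\infty\le2\eta,\qquad u^y(t_j,x_j)\ge\e/2.$$
Suppose that $u^y(t_j,x_j)\to1$ along a subsequence. By \eqref{H} applied to
$1-u^y$, we have $u^y(t_j-\tau,x_j)\to1$ for every $\tau>0$. By \eqref{N},
$\liminf u^0(t_j-\tau,x_j)$ is then bounded from below independently of $\tau$.
So \eqref{HT} gives $u^0(t_j,x_j)\to1$, which is false. We can therefore apply
\eqref{G2} to $u^y$, and we get $\limsup\Delta(t_j,u)\le2\eta$.
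\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:conv} part 2)]
Under \eqref{S}, $p^*$ is the only minimizer of $H(p)/p$, and it is a limit of
larger extreme numbers. Thus $\bar p=p^*$. Given $\e_0>0$, we may decrease $q$
and choose $p$ so that $q/p\le1+\e_0$. Let $S:=|I_t(n)|/n$. Then
$$1-\e_0\le\E S\le(1+2\e_0)\P(S>0)+\E[S;S>1+2\e_0].$$
By Lemma \ref{lem:I} 1), $\limsup_t\P(S>1+2\e_0)\le\P(B>\e_0n)$. By 2), we can
thus fix $n$ such that the last term above is less than $\e_0$ for large $t$.
Hence
$$\liminf_{t\to+\infty}\P\big(I_t(n)\ne\emptyset\big)\ge\frac{1-2\e_0}{1+2\e_0}.$$
By 3), $\limsup_t\P(\Delta(t,u)>\eta)\le4\e_0$ for all $\eta>0$. As $\e_0$ is
arbitrary and $D_0\le\Delta$, the proof is complete.
\end{proof}

\subsection{The critical foliation has finite length}\label{sec:length}

From now on we do not assume \eqref{S}.

\begin{prop}\label{pro:length}
We have $\E\Lambda(1)<+\infty$. In particular, the wave $\phi^*$ is stationary.
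\end{prop}

\begin{proof}
The family $(w^a)$ has finite length by \eqref{wa}. We show that it converges to
the critical foliation.

{\em Step 1.} Fix $\theta$ and $\eta>0$. By \eqref{mass},
$$\P\big(\pi_{t,0}\o\in G,\ \Delta(t,w^{a_t(0)})>\eta\big)
\le\E\Big[|I_t(1)|\,;\,\sup_{0\le a\le1}\Delta(t,w^a)>\eta\Big].$$
The solutions $w^a$, $0\le a\le1$, are admissible, and they are equicontinuous in
$a$ by \eqref{wa}. By Lemma \ref{lem:I} 2) and 3), the right-hand side tends to
$0$. Since $\P(G)$ is arbitrarily close to $1$, $\Delta(t,w^{a_t^\theta(0)})\to0$
in probability.

{\em Step 2.} Set $S_t:=a_t^{3/4}(0)-a_t^{1/4}(0)$. We bound it by an argument of
Dekking--Host type \cite{DH}. By stationarity in $x$,
$$\E S_t=\E\big|\{x:1/4\le w^0(t,x)\le3/4\}\big|\le\frac{16}{3m}\,
\E\int_\R f(t,x,w^0)\,dx.$$
The last integral is the derivative of $X_{w^0}(t)$. Moreover
$X_{w^0}(t)\le C(1+t)$, because $w^0\le e^{(q^2+M)t-qx}$. Hence $\E S_{t_j}$ is
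bounded along some sequence $t_j\to+\infty$.

{\em Step 3.} We now compute these objects at time $t_j$ in the medium
$\pi_{-t_j,0}\o$, so that time $t_j$ becomes time $0$ for $\o$. By Step 1, along
a subsequence, a.s.\ and for all rational $\theta$, the member of the family
$(w^a)$ which equals $\theta$ at the origin converges pointwise to
$U_\theta(0,\cdot)$ at that time. Passing to the limit in \eqref{wa} along
rational chains, we get $\ell_0(U_{1/4},U_{3/4})\le q\liminf_jS_{t_j}$. By
Fatou's lemma, $\E\,\ell_0(U_{1/4},U_{3/4})<+\infty$.

{\em Step 4.} For $h>0$, averaging over chains with step $h$ gives
$$\ell_0(U_{1/4},U_{3/4})\ge\frac1h\int_\R\log\mc R_0(U^{x+h},U^x)\,
\1_{\{U^x(0,0)\ge1/4,\ U^{x+h}(0,0)\le3/4\}}\,dx.$$
By stationarity, the mean of the right-hand side is
$$\frac1h\,\E\Big[\log\mc R_0(U^h,U^0)\,
\big|\{z:U^0(0,z)\ge1/4,\ U^h(0,z)\le3/4\}\big|\Big].$$
By the gradient bound, the set $\{|U^0(0,\cdot)-1/2|\le1/8\}$ has measure at least
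a deterministic $c_0>0$. The set $\{(U^h-U^0)(0,\cdot)>1/8\}$ has measure at most
$8h$. So $h^{-1}\E\log\mc R_0(U^h,U^0)$ is bounded as $h\to0$. For $h=2^{-k}$,
this quantity increases to $\E\Lambda(1)$. We conclude with Lemma \ref{lem:fol}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:conv} part 1)]
By Lemma \ref{lem:phase}, it suffices to treat a step solution $u=u^y$. Let
$\e\in(0,1/6)$ and $\lambda:=1+\e$. For $t\ge0$, let $W_t=U^{b(t)}$ be the lowest
critical solution such that $u(t,\cdot)\le\lambda W_t(t,\cdot)$. It exists for
$t=0$. By \eqref{ratio}, it exists for all $t$, and $b$ is nonincreasing.

We have $\mc R_t(u,W_t)=\lambda$ for $t>0$. Indeed, $u(t,\cdot)$ has a Gaussian
tail, while by \eqref{H} an entire solution decays more slowly than any Gaussian.
So $u(t,x_0)<W_t(t,x_0)$ for some $x_0$. The critical solutions slightly below
$W_t$ then lie above $u(t,\cdot)$ on $[x_0,+\infty)$, by steepness. Their ratio to
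$W_t$ is uniformly close to $1$ on $(-\infty,x_0]$. Thus $\mc R_t(u,W_t)<\lambda$
would contradict the minimality of $W_t$.

Next, $b(t)=o(t)$. Let $\eta>0$ be small and $c:=c^*+\eta/2$. We apply Birkhoff's
theorem in $x$ to the level sets of the constant in \eqref{tail} for $U^0$. We
find $C$ and $y_t=-\eta t+o(t)$ such that
$U^{y_t}(t,x)\le Ce^{-p(x-y_t-ct)}$. At $x=(c^*-\eta/4)t$ this bound tends to $0$,
whereas $u\to1$ by Lemma \ref{lem:spread}. So $b(t)>y_t$ for large $t$.

Set $\beta(t):=\Lambda(b(t-1))-\Lambda(b(t))\ge0$. By Proposition
\ref{pro:length} and Lemma \ref{lem:fol},
$$\int_1^T\beta(t)\,dt\le\Lambda(b(0))-\Lambda(b(T))=o(T).$$
Moreover
$\mc R_{t-1}(u,W_t)\le\lambda\,\mc R_{t-1}(W_{t-1},W_t)\le\lambda e^{\beta(t)}$.
Hence Lemma \ref{lem:contact} applies to $u$ and $W_t$ for all $t$ outside a set
of density zero. It gives a point $\bar x$ such that $u(t,\bar x)<2\e$ and
$$W_t(t,\cdot)\le u(t,\cdot)\le(1+\e)W_t(t,\cdot)\quad\text{in }(-\infty,\bar x].$$
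For large $t$ we have $\bar x\ge0$, so $D_{2\e}(t)\le\e$. Since $D_{\e'}\le D_{2\e}$
when $2\e\le\e'$, the result follows by letting $\e\to0$.
\end{proof}

\section{Proof of the classification}

In this section, given a stationary wave $(\psi,X)$ with speed $c$, we call
$\mathbb Q=\rho\,\P$ its invariant measure, $V^x$ the associated solution with
position $x$ at time $0$, and $V:=V^0$.

First, $c\ge c^*$. Indeed, for $0<v<c^*$, Lemma \ref{lem:spread} gives
$V(t,\cdot)\to1$ uniformly on $[0,vt]$. As $1-V$ is a subsolution of the heat
equation, $\int_{-\infty}^0(1-V(t,\cdot))=O(\sqrt t)$. Thus
$\liminf X(t)/t\ge v$.

\subsection{Uniqueness when $c=c^*$}

Let $\lambda>1$. Let $W_t$ be the highest critical solution such that
$W_t(t,\cdot)\le\lambda V(t,\cdot)$. It is well defined: if
$V(t,\cdot)\ge1/\lambda$ on $(-\infty,x_0]$, the critical solution which meets $V$
at $(t,x_0)$ satisfies this inequality by \eqref{steep}, and very high ones do
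not. By \eqref{ratio}, $W_t$ is nondecreasing in $t$. The sequence
$\ell_k(W_k,W_{k+1})\ge0$ is stationary under $\mathbb Q$, and
\begin{equation}\label{sum}
\sum_{k=0}^{n-1}\ell_k(W_k,W_{k+1})\le\ell_0(W_0,W_n).
\end{equation}
Let $\eta\in(0,c^*)$. The $\P$-law of $U^{\eta n}(0,\eta n)>0$ does not depend on
$n$, and $X(n)=c^*n+o(n)$. So $U^{\eta n}(n,X(n))\to1$ in probability, by Lemma
\ref{lem:spread}. The $\mathbb Q$-law of $W_n(n,X(n))<1$ does not depend on $n$
either. Therefore $W_n\le U^{\eta n}$ with probability tending to $1$. Since
$\Lambda(x)=O(x)$ and $\eta$ is arbitrary, the sum in \eqref{sum} is $o(n)$ in
probability. By Birkhoff's theorem its terms vanish. We have shown that, a.s.,
$W_0=W_1$ for all rational $\lambda>1$.

Let $x_0\in\R$, and let $U$ be the critical solution with $U(1,x_0)=V(1,x_0)$. By
\eqref{steep}, $U(1,\cdot)\le V(1,\cdot)$ on $[x_0,+\infty)$. Suppose that
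$\mc R_1(U,V)>1$. As $V(1,\cdot)$ is bounded away from $0$ on $(-\infty,x_0]$,
this ratio is finite, and Lemma \ref{lem:contact} with a small $\e$ shows that
$\mc R_0(U,V)>\mc R_1(U,V)$. For a rational $\lambda$ between these two numbers,
we get $W_0<U\le W_1$, which is impossible. Thus $\mc R_1(U,V)=1$, and by
\eqref{steep} $U(1,\cdot)=V(1,\cdot)$ on $(-\infty,x_0]$. Distinct critical
solutions do not meet, so $U$ does not depend on $x_0$, and
$V(1,\cdot)=U(1,\cdot)$. This means that
$\psi(\cdot,\Phi_1\o)=\phi^*(\cdot,\Phi_1\o)$. Hence $\psi=\phi^*$ a.s.

\subsection{Construction of the waves when $c>c^*$}\label{sec:fast}

As in \cite{NR,Zlatos}, we start from a positive entire solution $Z$ of
\eqref{lin}. The function $\min(1,Z)$ is a supersolution of \eqref{eq}. The
solutions $u_n$ which are equal to it at time $-n$ decrease to the largest entire
solution below $Z$, which we call $\mc U[Z]$. By \eqref{ratio},
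\begin{equation}\label{UZ}
\mc U[Z]\le\mc U[\lambda Z]\le\lambda\,\mc U[Z]\quad\text{for }\lambda\ge1.
\end{equation}

Let $p\in\mc P\cap(0,p^*)$ and $c:=H(p)/p$. For small $\gamma\in(0,1]$,
\begin{equation}\label{gamma}
H((1+\gamma)p)<(1+\gamma)H(p).
\end{equation}
By \eqref{L}, the function $k(s):=\int K(0,0;s,y)Z_p(s,y)^{1+\gamma}dy$ then
decays exponentially as $s\to-\infty$. For $Z=\lambda Z_p$, Duhamel's formula and
the inequality $\min(1,Z)\ge Z-Z^{1+\gamma}$ give
$$u_n(0,0)\ge\lambda-\lambda^{1+\gamma}\Big(k(-n)+M\int_{-\infty}^0k(s)\,ds\Big).$$
So $\mc U[\lambda Z_p]>0$ for small $\lambda$, hence for all $\lambda>0$.

Choose $\theta>0$ such that $G:=\{\mc U[Z_p](0,0)\ge\theta\}$ has positive
probability. By \eqref{cocycle}, $\mc U[\lambda Z_p](t,x)\ge\theta$ whenever
$\pi_{t,x}\o\in G$ and $\lambda Z_p(t,x)\ge1$. Recall that
$\log Z_p=-p(x-ct)+o(|t|+|x|)$. From \eqref{dense} and \eqref{HT}, we deduce that
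$\mc U[\lambda Z_p]$ is a $c$-front and that it tends to $1$ as
$\lambda\to+\infty$. It tends to $0$ as $\lambda\to0$, and it is continuous in
$\lambda$ by \eqref{UZ}. By the strong maximum principle, these solutions form a
foliation.

Let $\lambda(x,\o)$ be the smallest parameter of the member with position $x$ at
time $0$. By \eqref{UZ}, the length function of this foliation satisfies
$\Lambda(n)\le\log(\lambda(n)/\lambda(0))$. By \eqref{cocycle},
$\lambda(n,\o)Z_p(0,n,\o)=\lambda(0,\pi_{0,n}\o)$, so $n^{-1}\log\lambda(n)\to p$
in probability. Birkhoff's theorem gives $\E\Lambda(1)\le p$. Lemma
\ref{lem:fol} then provides a stationary wave with speed $c$.

\subsection{Uniqueness when $c>c^*$}

Let $(\psi,X)$ be a stationary wave with speed $c>c^*$, and let $p\in(0,p^*)$ be
defined by $H(p)=cp$. We prove that $p\in\mc P$ and that $V=\mc U[\lambda Z_p]$
for some $\lambda$. This will complete the proof of Theorem \ref{thm:class}.

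\begin{lem}\label{lem:ZV}
Almost surely, $\int K(t,x;-n,y)V(-n,y)dy$ increases to a positive entire solution
$Z^V$ of \eqref{lin}, and
\begin{equation}\label{ZV}
V=\mc U[Z^V],\qquad\log Z^V(t,x)\le H(p)t-px+o(|t|+|x|).
\end{equation}
\end{lem}

\begin{proof}
By stationarity, there is a.s.\ $\delta>0$ such that
$\delta\le V(t,X(t))\le1-\delta$ on a set of times with positive density at
$\pm\infty$. By \eqref{HT}, $V$ is therefore a $c$-front.

We claim that $\log V\le-p(x-ct)+o(|t|+|x|)$. Otherwise there are points
$(s_n,y_n)=r_n(s,y)+o(r_n)$ at which $V\ge e^{-\alpha r_n}$, with
$0\le\alpha<p(y-cs)$. Let $v$ be a subgradient of $H$ at $p$. Then $v<c$, because
$H(p^*)<cp^*$, and $L(v)=-p(c-v)$. Choose $\tau$ such that
$\alpha<p(c-v)\tau<p(y-cs)$. Lemma \ref{lem:spread} gives $V\to1$ at the points
$r_n(s+\tau,y+v\tau)$. This is impossible, since $y+v\tau>c(s+\tau)$.

By Duhamel's formula, the integrals in the statement increase to
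$$Z^V(t,x)=V(t,x)+\int_{-\infty}^t\!\int_\R K(t,x;s,y)\big(\mu V-f(V)\big)\,dy\,ds.$$
We have $\mu V-f(V)\le MV^{1+\gamma}$. By the claim, \eqref{L} and \eqref{gamma},
the double integral is at most $\exp\big((1+\gamma)(H(p)t-px)+o(|t|+|x|)\big)$. As
$\gamma$ is arbitrarily small, the bound in \eqref{ZV} follows. Finally,
$\mc U[Z^V]-V$ is a nonnegative subsolution of \eqref{lin}. It is thus bounded by
$\int K(t,x;-n,y)(Z^V-V)(-n,y)dy$, which tends to $0$.
\end{proof}

\begin{lem}\label{lem:prop}
Almost surely, $Z^{V^x}$ is a multiple of $Z^V$ for a.e.\ $x$.
\end{lem}

\begin{proof}
Fix $b\in\R$ and define $x_b$ by $\int_0^{x_b}\rho(\pi_{0,x}\o)dx=b$. Set
$$Z:=Z^V+Z^{V^{x_b}},\qquad h:=Z^V/Z\in(0,1).$$
By Fubini's theorem, it suffices to show that $h$ is a.s.\ constant. Since
$(\Phi_t)$ is a flow, the curves $t\mapsto\chi_t(x)$ do not meet, and $\chi_t$ is
an increasing bijection. By Lemma \ref{lem:transport}, the functions $Z$ and $h$,
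seen from the points $(k,X(k))$, $k\in\mathbb Z$, form a stationary sequence
under $\mathbb Q$. We will show that a nonconstant $h$ would have too many nodal
domains.

{\em Step 1: a backward diffusion.} Let $(\xi_s)_{s\le t}$ be the Markov process,
running backward in time, with transition density $K(t,x;s,y)Z(s,y)/Z(t,x)$. On
$[s,t]$, its law has density $e^{\int_s^t\mu}Z(s,\xi_s)/Z(t,x)$ with respect to
the Brownian motion with generator $\partial_{xx}$. For every positive entire
solution $\tilde Z$ of \eqref{lin}, $(\tilde Z/Z)(s,\xi_s)$ is a continuous
positive martingale, so it is a.s.\ bounded. Let $r\in\R$ and
$\Gamma(s):=X(s)+r$. By \eqref{ZV} and because $c>c^*$, the ratio $Z_{p^*}/Z$
tends to $+\infty$ as $s\to-\infty$, uniformly in $y\le\Gamma(s)$. Hence
$\xi_s>\Gamma(s)$ for all sufficiently negative $s$.

{\em Step 2: walls.} Suppose that $h$ is nonconstant with positive probability.
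Then there are deterministic $\beta$ and $r$ such that, with positive probability,
$h-\beta$ takes both signs on the left of $\Gamma$. Say that a backward path
{\em exits at time $t$} if it is on $\Gamma$ at time $t$ and strictly on its right
at all earlier times. Call a path {\em high} if $h>\beta$ along it, and {\em low}
if $h<\beta$ along it. As $h(s,\xi_s)$ is a bounded martingale, the process
started at a point where $h>\beta$ is high with positive probability. The same
holds for low paths. By Step 1, some low path has an exit time. By Poincar\'e's
recurrence theorem, the exit times of low paths are then unbounded in both
directions. (Events defined by the existence of a path are analytic, hence
measurable after completion.)

Call an integer $k$ {\em $R$-good} if there are two low paths exiting at times
$t^-<t^+$ in $[k-R,k+R]$, and a point $z$ within distance $R$ of $(k,X(k))$, such
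that the following holds: $Z(z)\ge1/R$ and, with probability at least $1/R$, the
process started at $z$ is high and exits in $(t^-,t^+)$. For $R$ large, $0$ is
$R$-good with positive probability. By Birkhoff's theorem, on an event of positive
probability there is $\delta>0$ such that, for large $n$, the interval $[R,n]$
contains at least $\delta n$ integers which are $R$-good and more than $2R$ apart.
We fix $\o$ in this event.

To each of these integers we associate a {\em channel}: the region of $\{s\le0\}$
between its two low paths. High and low paths never meet. So the process started
at $z$ stays in the channel for $s\le0$ with probability at least $1/R$.
Moreover, choose for each of the integers one high path exiting in $(t^-,t^+)$.
These paths are ordered, and each channel lies between the paths chosen for the
previous and the next integers. Therefore a point belongs to at most two channels.

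{\em Step 3: some channel is narrow.} Let $p_-<0$ be extreme. At the starting
points $z$ we have $Z_{p_-}/Z\le e^{Cn}$. By \eqref{ZV} and Doob's inequality,
there is $C'$ such that each of the processes stays in $\{x\le C'n\}$ down to time
$-n$, with probability at least $1-e^{-n}$. We may also assume that
$\Gamma\ge-C'n$ on $[-n,0]$. One of the channels meets
$[-n,0]\times[-C'n,C'n]$ in a set $O$ of area at most $An$, where
$A:=4C'/\delta$. For at least $n/2$ integers $j\in[-n,-1]$, there is then a time
$s_j\in[j+1/4,j+3/4]$ at which the section of $O$ has measure at most $4A$.

Given its values at integer times, the process is made of independent bridges.
Each has density at least $e^{-M}$ with respect to a Brownian bridge. At time
$s_j$ the latter is Gaussian, with variance at least $3/8$. So the bridge is
outside $O$ at that time with probability at least some $\delta'>0$, which depends
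only on $A$ and $M$. We conclude that
$$1/R\le(1-\delta')^{n/2}+e^{-n}$$
for all large $n$. This is a contradiction.
\end{proof}

By Lemmas \ref{lem:prop} and \ref{lem:transport}, the function $Z^V/Z^V(0,0)$
satisfies \eqref{cocycle} for a.e.\ $(s,y,\o)$. Its logarithm at $(1,0)$ is
bounded from below by \eqref{H}. It is thus integrable, by \eqref{ZV} and
Birkhoff's theorem. By Lemma \ref{lem:slope} in the Appendix, and the remark which
follows it, $\log Z^V$ is asymptotic to a linear function. By \eqref{ZV} this
function lies below $H(p)t-px$ on $\R^2$, so it is equal to it. Hence $p\in\mc P$,
and $Z^V$ is a multiple of $Z_p$ by Proposition \ref{pro:exp}. By \eqref{ZV}, $V$
is the member with position $0$ of the foliation of Section \ref{sec:fast}.
Theorem \ref{thm:class} is proved.\qed

\appendix
\section{Appendix}

Proposition \ref{pro:shape} is of a standard type, see \cite{KV,NX}. We include a
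proof because $\mu$ is only measurable.

\begin{proof}[Proof of Proposition \ref{pro:shape}]
Inequality \eqref{H} applies to $K$ in both pairs of variables. Thus:
\begin{itemize}
\item[$(*)$] if the time interval is lengthened by $\tau\ge1$ at one end, and the
corresponding point is moved by $O(\tau)$, then $\log K$ decreases by at most
$O(\tau)$.
\end{itemize}
The function
$\underline K(t,x;s,y):=\inf_{|y'-y|\le1}\int_{x-1}^{x+1}K(t,x';s,y')dx'$ is
supermultiplicative. For rational $v$, Kingman's theorem shows that
$-n^{-1}\log\underline K(n,vn;0,0)$ has a limit $L(v)$, invariant under
$\pi_{1,v}$. By $(*)$, the limit is the same for $K$, and it is invariant under
all translations. It is therefore deterministic. It is convex by
supermultiplicativity and stationarity, and it satisfies the stated bounds by the
Gaussian estimates. We extend it to $\R$ by continuity.

By $(*)$ again, $r^{-1}\log K(rt,rx;0,0)\to-tL(x/t)$ locally uniformly in
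$\{t>0\}$. By Egorov's theorem this is also uniform in $\o$ on an event $G$ of
positive probability. For a starting point $r(s,y)+o(r)$, we use \eqref{dense} to
find points $r(s\pm\delta,y)+o(r)$ at which the medium belongs to $G$. We apply
$(*)$ and let $\delta\to0$. This proves the result in the region where
$t-s\ge\e(|s|+|t|+|x|+|y|)$, for any $\e>0$. Elsewhere, it suffices to note that
$\log K$ and $-(t-s)L$ are both within $C(t-s)$ of $-(x-y)^2/(4(t-s))$.
\end{proof}

Exponential solutions are the correctors of homogenization and the Busemann
functions of directed polymers \cite{BL,JR}. The selection of extreme exponents
below follows the idea of \cite{CS}, and the ordering argument is adapted from
\cite{DGR}.

Consider random functions $\eta$, possibly defined on an extension of $\O$, such
that $\eta(0,0)=0$ and $e^\eta$ is an entire solution of \eqref{lin}. We call
$\eta$ a {\em cocycle} if $\E\eta(1,0)<+\infty$ and the law of $(\o,\eta)$ is
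invariant under the maps $(\o,\eta)\mapsto(\pi_z\o,\eta(z+\cdot)-\eta(z))$,
$z\in\R^2$.

\begin{lem}\label{lem:slope}
If $\eta$ is a cocycle, then $\E(\partial_x\eta)^2<+\infty$, and there is a random
variable $\mathbf p$ such that
$$\eta(t,x)=H(\mathbf p)t-\mathbf px+o(|t|+|x|),\qquad
\E\eta(t,x)=\E[H(\mathbf p)t-\mathbf px].$$
Two cocycles with an invariant joint law and the same $\mathbf p$ are equal.
\end{lem}

\begin{proof}
By \eqref{H}, for $R\ge1$,
\begin{equation}\label{osc}
\sup_{[-R,R]^2}|\eta|\le\eta(2R,0)-\eta(-2R,0)+C_R.
\end{equation}
So the left-hand side is integrable. Testing the equation
\begin{equation}\label{HJ}
\partial_t\eta=\partial_{xx}\eta+(\partial_x\eta)^2+\mu
\end{equation}
against a bump function, we see that $(\partial_x\eta)^2$ is integrable too.

For rational $z$, $\eta(nz)/n$ converges by Birkhoff's theorem. The limit is
invariant under all translations, because the law of $\eta(z'+nz)-\eta(nz)$ does
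not depend on $n$. It is thus the conditional expectation of $\eta(z)$ given the
invariant events, and it has the form $\boldsymbol\lambda t-\mathbf px$. By
\eqref{H}, $\eta=\boldsymbol\lambda t-\mathbf px+o(|t|+|x|)$. The identity
$e^{\eta(t,0)}=\int K(t,0;0,y)e^{\eta(0,y)}dy$ and \eqref{L} give
$\boldsymbol\lambda=H(\mathbf p)$.

Given two cocycles $\eta,\eta'$ as in the statement, set
$\zeta:=\partial_x(\eta'-\eta)$ and $b:=\partial_x(\eta'+\eta)$. These functions
are continuous, and $\partial_t\zeta=\partial_x(\partial_x\zeta+b\zeta)$ weakly.
By Kato's inequality,
$$\partial_{xx}\zeta_++\partial_x(b\zeta_+)-\partial_t\zeta_+$$
is a nonnegative distribution. Its mean is zero, since $\zeta_+$ and $b\zeta_+$
are stationary and integrable. So it vanishes, and $\zeta_+$ and $\zeta_-$ are
nonnegative weak solutions. By the Harnack inequality \cite{Aronson}, such a
solution which is positive at one point is positive at all later times. Hence
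$\zeta$ does not take both signs. It is stationary and has zero spatial average,
so $\zeta=0$. Then \eqref{HJ} gives $\eta=\eta'$.
\end{proof}

We remark that if a measurable family $Z$ satisfies \eqref{cocycle} for a.e.\
$(s,y,\o)$, then it has a version which satisfies it everywhere on an invariant
set of probability $1$. Indeed, consider the set of $\o$ for which there is a
positive entire solution $\tilde Z$, with $\tilde Z(0,0)=1$, such that
$\tilde Z(z+\cdot)/\tilde Z(z)=Z(\cdot,\pi_z\o)$ for a.e.\ $z$. This set is
invariant and has probability $1$, and $\tilde Z$ is unique.

\begin{proof}[Proof of Proposition \ref{pro:exp}]
Uniqueness follows from Lemma \ref{lem:slope}: the logarithm of an exponential
solution is a cocycle, by \eqref{H} and Birkhoff's theorem.

Let $p$ be extreme. The statement involves only the field $\mu$, so we may take
for $\O$ the weak-$*$ compact set $\{m\le\mu\le M\}\subset L^\infty(\R^2)$. Let
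$Z$ solve \eqref{lin} with $Z(0,x)=e^{-px}$. By \eqref{L} and the Gaussian bounds,
$t^{-1}\E\log Z(t,0)\to H(p)$. Let $\tau$ be uniform in $[\sqrt T,T]$ and
independent of $\o$, and set
$$\eta_T(t,x):=\log Z(\tau+t,x)-\log Z(\tau,0).$$
Then $\E\eta_T(t,x)\to H(p)t-px$ as $T\to+\infty$. By \eqref{osc} and parabolic
estimates, the laws of $(\pi_{\tau,0}\o,\eta_T)$ are tight for the locally uniform
convergence. Let $(\o,\eta)$ have a limit law. This law is invariant, its first
marginal is $\P$, and $e^\eta$ solves \eqref{lin}. By \eqref{H} and Fatou's lemma,
$\E\eta(1,0)\le H(p)$. So $\eta$ is a cocycle and $\E H(\mathbf p)\le H(p)$.

For a bump function $\varphi$, the variables $\int\varphi\,\partial_x\eta_T$ have
mean $-p\int\varphi$. They are bounded in $L^2$ by \eqref{osc} and \eqref{HJ}.
Hence $\E\mathbf p=p$, and there is equality in Jensen's inequality
$H(\E\mathbf p)\le\E H(\mathbf p)$. As $p$ is extreme, $\mathbf p=p$ a.s.

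Finally, take two copies of $\eta$ which are independent given $\o$. Their joint
law is invariant, so they are equal by Lemma \ref{lem:slope}. Thus $\eta$ is a
measurable function of $\o$, and a version of $e^\eta$ is an exponential solution.
\end{proof}

\end{document}
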